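\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\GCE}{GCE}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\partial\mathbb{D}}

\title{Inner metrics and invariant subspaces of Bergman spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Ivrii recently proved that the cyclic subspaces of $A^2_1$ are parametrized by inner functions modulo automorphisms of the disk. We extend this parametrization to all Bergman spaces $A^p_\alpha$ with $0<p<\infty$ and $\alpha>-1$, and to all invariant subspaces of index one. The parameters are the solutions of a Gauss curvature equation which satisfy a divergence condition at almost every boundary point. We describe each subspace by a boundary condition and construct a generator for it. In particular, every invariant subspace of $A^p_\alpha$ of index one is cyclic. The correspondence is an order-preserving homeomorphism, and it gives the norms of point evaluations up to a constant factor.
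\end{abstract}

\section{Introduction}

An {\em inner function} is a bounded holomorphic function on the unit disk $\D$ whose boundary values have modulus one almost everywhere. Beurling used these functions to classify the invariant subspaces of $H^2$. Ivrii \cite{I1,I2} found a counterpart for the Bergman space $A^2_1$: each non-zero cyclic subspace is generated by the derivative of an inner function, which is unique up to post-composition with an automorphism of $\D$. His proof is tied to $A^2_1$ by Liouville's formula for metrics of constant curvature. We show that if one works with the metrics themselves, then the correspondence holds for every exponent and every standard weight.

Throughout the paper, $0<p<\infty$ and $\omega$ is a smooth positive function on $\D$ such that, for some $K\ge0$,
\begin{equation}\label{eq:weight}
\Delta\log\omega\ge-\frac{K}{(1-|z|^2)^2}.
\end{equation}
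The space $A^p_\omega$ consists of the holomorphic functions with $\|f\|^p=\int_\D|f|^p\omega\,dA<\infty$. The weights $\omega=(1-|z|^2)^\alpha$, $\alpha>-1$, satisfy (\ref{eq:weight}) and give the standard spaces $A^p_\alpha$. A closed subspace $X$ with $zX\subset X$ is called {\em invariant}, and its {\em index} is $\dim X/zX$. The closure $[H]$ of the polynomial multiples of a function $H$ is called a {\em cyclic subspace}. Non-zero cyclic subspaces have index one.

Put $\rho=\omega/(1-|z|^2)$. By a {\em metric}, we mean a function $\lambda=|H|e^u$, where $H\not\equiv0$ is holomorphic and $u\in C^2(\D)$ solves
\begin{equation}\tag{$\GCE_H$}
\Delta u=\rho\,|H|^pe^{pu}.
\end{equation}
Thus $\Delta\log\lambda=\rho\lambda^p$ away from the zeros of $H$. We call $\lambda$ {\em inner} if
\begin{equation}\label{eq:inner}
\int_\D\frac{(1-|\zeta|^2)^2}{|\xi-\zeta|^2}\,\rho(\zeta)\lambda(\zeta)^p\,dA(\zeta)=\infty\qquad\text{for a.e. }\xi\in\T.
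\end{equation}
Writing $\langle\phi\rangle_r=\int_{\T}\phi(r\xi)\,|d\xi|$, we associate to $\lambda$ the space
$$
X_\lambda=\Bigl\{f\in A^p_\omega\ :\ |f|/\lambda\text{ is locally bounded and }\lim_{r\to1}\bigl\langle(|f|/\lambda)^p\bigr\rangle_r=0\Bigr\}.
$$

\begin{theorem}\label{main-thm}
The map $\lambda\mapsto X_\lambda$ is a bijection from the inner metrics onto the invariant subspaces of $A^p_\omega$ of index one. All of these subspaces are cyclic. Moreover, the following hold for inner metrics.
\begin{enumerate}[label={\em(\alph*)}]
\item $X_{\lambda_1}\subset X_{\lambda_2}$ if and only if $\lambda_1\le\lambda_2$.
\item With constants depending only on $p$ and $K$,
$$
\sup\bigl\{|f(a)|^p:f\in X_\lambda,\ \|f\|\le1\bigr\}\asymp\frac{\lambda(a)^p}{1-|a|^2},\qquad a\in\D.
$$
\item If $f\in A^p_\omega$ and $|f|/\lambda$ is locally bounded, then $f\in X_\lambda$ if and only if $\sup_r\langle(\log^+(|f|/\lambda))^2\rangle_r<\infty$.
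\item $X_{\lambda_n}\to X_\lambda$ if and only if $\lambda_n\to\lambda$ locally uniformly.
\end{enumerate}
\end{theorem}

In (d), $X_n\to X$ means that every $f\in X$ is a norm limit of functions $f_n\in X_n$, and that every norm limit of functions $f_{n_j}\in X_{n_j}$, $n_j\to\infty$, lies in $X$.

For $A^2_1$, we have $\rho=1$. By Liouville's theorem \cite[Theorem 3.3]{KR}, the metrics are then the pullbacks $F^*\lambda_\D=2|F'|/(1-|F|^2)$ by non-constant holomorphic self-maps $F$ of $\D$, and the metric determines $F$ up to post-composition with an automorphism. In this case, we obtain:

\begin{corollary}\label{cor}
Let $F$ be a non-constant holomorphic self-map of $\D$. We work in $A^2_1$, and $q$ denotes a holomorphic function on $\D$.
\begin{enumerate}[label={\em(\roman*)}]
\item The metric $\lambda=F^*\lambda_\D$ is inner if and only if $F$ is inner. In this case,
$$
[F']=X_\lambda=\Bigl\{qF'\in A^2_1\ :\ \lim_{r\to1}\bigl\langle|q|^2(1-|F|^2)^2\bigr\rangle_r=0\Bigr\},
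$$
and the reproducing kernel $\mathcal K$ of $[F']$ satisfies, with absolute constants,
$$
\mathcal K(a,a)\asymp\frac{|F'(a)|^2}{(1-|F(a)|^2)^2(1-|a|^2)}.
$$
\item Whether or not $F$ is inner, if $qF'\in A^2_1$ and $\log^+\bigl(|q|(1-|F|^2)\bigr)$ has bounded $L^2$ means, then $qF'\in[F']$.
\end{enumerate}
\end{corollary}

Theorem \ref{main-thm} and part (i) contain the main theorem of \cite{I2}. Part (ii) contains \cite[Theorem 3.1]{I2}, in which $q$ is zero-free and $|q|(1-|F|^2)$ is bounded. Our proofs do not use these two results.

\subsection{Canonical solutions}

The metric of a cyclic subspace can be computed from any generator. For $H\in A^p_\omega\setminus\{0\}$, let $u_{H,n}$ be the solution of $(\GCE_H)$ with constant boundary values $n$; we construct it in Section \ref{sec:cyclic}. Following \cite{I1}, we call $u_{H,\infty}=\lim_{n\to\infty}u_{H,n}$ the {\em canonical solution}, and we set $\lambda_H=|H|e^{u_{H,\infty}}$.

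\begin{theorem}\label{canonical-thm}
For every $H\in A^p_\omega\setminus\{0\}$, the function $\lambda_H$ is an inner metric and $[H]=X_{\lambda_H}$. In particular, $H$ generates all of $A^p_\alpha$ if and only if
$$
\lambda_H(z)^p=\frac{4(\alpha+1)}{p\,(1-|z|^2)^{\alpha+1}}.
$$
\end{theorem}

\subsection{Earlier work}

The link between $A^2_1$ and the Gauss curvature equation is due to Kraus \cite{Kraus}, who used it to study zero sets. Aleman, Richter and Sundberg \cite{ARS} proved that every invariant subspace $X\subset A^2_0$ is generated by $X\ominus zX$, and Shimorin \cite{Sh} extended this to $A^2_\alpha$ with $-1<\alpha\le1$. Hence, in these spaces, subspaces of index one were known to be cyclic. That method cannot reach $\alpha>1$, since Lin, Xu and Yu \cite{LXY} have recently shown that for every such $\alpha$, there is a subspace of index one which is not generated by $X\ominus zX$. For $A^p_0$, it is shown in \cite{ARS} that a subspace which is already known to be cyclic is generated by its extremal function. We have not found in the literature a proof that index one implies cyclicity in $A^p_\alpha$ when $p\ne2$ or $\alpha>1$. The supremum in (b) is, up to normalization, the majorization function of \cite{ARS2}. We do not classify subspaces of higher index.

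Our generator is neither an extremal function nor the derivative of an inner function. It is built with the kernel that Luecking \cite{Lue} introduced to study zero sequences, and its norm is estimated by a telescoping device of the kind used by Jones \cite{Jones}. Approximation by dilates appears in both \cite{ARS} and \cite{I2}, and we take from \cite{I2} the splitting of the disk into a ball and an annulus of Carleson squares. With our generator, a single dilation replaces the homotopy of \cite{I2}. The passage from cyclic subspaces to subspaces of index one is modelled on Frostman's theorem on shifts of inner functions.

\section{Preliminaries}

We write $d$ for the hyperbolic distance and $D(z,R)$ for the hyperbolic ball, which is a Euclidean disk of area $\asymp(1-|z|)^2$. Unless stated otherwise, implicit constants depend only on $p$, $K$ and the radii of the hyperbolic balls involved.

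Since $\omega$ is positive and continuous, bounded subsets of $A^p_\omega$ are normal families, and multiplication by $z-a$ is bounded below for $a\in\D$. By dominated convergence, invariant subspaces are stable under multiplication by $H^\infty$.

Given a metric $\lambda=|H|e^u$, we write $m=\rho\lambda^p=\Delta u$. We begin with a version of Ahlfors' lemma.

\begin{lemma}\label{ahlfors}
Every metric satisfies $m(z)\le\frac{K+8}{p}\,(1-|z|^2)^{-2}$.
\end{lemma}

\begin{proof}
Where $m>0$, we have $\Delta\log m\ge pm-K(1-|z|^2)^{-2}$. For $r<1$, the function $(r^2-|z|^2)^2m$ attains its maximum over $\{|z|\le r\}$ at an interior point where $m>0$. At this point, $\Delta\log m\le8r^2(r^2-|z|^2)^{-2}$, and so $p\,(r^2-|z|^2)^2m\le K+8$. Now let $r\to1$.
\end{proof}

Let $G(z,\zeta)=\log\bigl|\frac{1-\bar\zeta z}{z-\zeta}\bigr|$. For $f\in A^p_\omega$, the Green potential
$$
U_f(z)=\frac p{2\pi}\int_\D G(z,\zeta)\,\rho(\zeta)|f(\zeta)|^p\,dA(\zeta)
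$$
is $C^2$, and it satisfies $\Delta U_f=-p\rho|f|^p$ and $\langle U_f\rangle_r\to0$. If $f_n\to f$ in norm, then $U_{f_n}\to U_f$ pointwise.

We call $\sigma=|f|e^v$ a {\em submetric} if $f\not\equiv0$ is holomorphic, $v\in C^2(\D)$ and $\Delta v\ge\rho\sigma^p$. Since $-\Delta\log W\ge-\Delta W/W$ for positive $W\in C^2(\D)$,
\begin{equation}\label{eq:sub}
\Delta W\le-p\rho|f|^p\quad\Longrightarrow\quad|f|\,W^{-1/p}\text{ is a submetric.}
\end{equation}

\begin{lemma}\label{potential}
For every metric $\lambda$,
$$
X_\lambda=\{f\in A^p_\omega:|f|^p\le\lambda^pU_f\}.
$$
Consequently, $X_\lambda$ is a closed invariant subspace. If $f\in X_\lambda$ and $\Phi=(|f|/\lambda)^p$, then
\begin{equation}\label{eq:energy}
\int_\D|\nabla\Phi^{1/2}|^2(1-|z|^2)\,dA<\infty.
\end{equation}
\end{lemma}

\begin{proof}
The inclusion $\supset$ is clear. Let $f\in X_\lambda\setminus\{0\}$. Then $q=f/H$ is holomorphic, $\Phi=|q|^pe^{-pu}$ is continuous, and $\Phi^{1/2}\in W^{1,2}_{\rm loc}$. Away from the zeros of $q$,
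$$
\Delta\Phi=\Phi|\nabla\log\Phi|^2-p\,\Phi m=4|\nabla\Phi^{1/2}|^2-p\rho|f|^p.
$$
As isolated points are removable, $S=\Phi-U_f$ is subharmonic on $\D$ and $\Delta S\ge4|\nabla\Phi^{1/2}|^2$. The means of $S^+\le\Phi$ tend to zero, so $S\le0$. The Poisson--Jensen formula for $S$ gives (\ref{eq:energy}). Finally, $X_\lambda$ is linear and invariant by its definition, and the inequality $|f|^p\le\lambda^pU_f$ passes to norm limits.
\end{proof}

The next lemma is well known for Banach spaces \cite{Richter}. We include a proof which also covers $p<1$.

\begin{lemma}\label{division}
Let $X$ be an invariant subspace of index one, and let $Z$ be its set of common zeros. If $a\in\D\setminus Z$, $f\in X$ and $f(a)=0$, then $f/(z-a)\in X$.
\end{lemma}

\begin{proof}
Let $T=\{a\in\D:\dim X/(z-a)X=1\}$. We have $a\in T$ precisely when, for some $e\in X$, the operator $(c,h)\mapsto ce+(z-a)h$ from $\mathbb C\oplus X$ to $X$ is bijective. By the open mapping theorem and the Neumann series, both valid for $p<1$, the set $T$ is open. It contains $0$.

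A point $a\notin Z$ lies in $T$ if and only if the conclusion of the lemma holds at $a$, that is, if and only if
$$
\frac{e(a)f-f(a)e}{z-a}\in X\qquad\text{for all }e,f\in X.
$$
This function depends continuously on $a$ in norm. Hence $T\setminus Z$ is non-empty, open and closed in the connected set $\D\setminus Z$.
\end{proof}

\section{Construction of a generator}

Let $\lambda=|H|e^u$ be a metric. We define
\begin{equation}\label{eq:w}
w(z)=\frac1{2\pi}\int_\D\biggl(-G(z,\zeta)+\frac{1-|\zeta|^2}2\,\re\frac{1+\bar\zeta z}{1-\bar\zeta z}\biggr)m(\zeta)\,dA(\zeta)
\end{equation}
and, for $0\le t\le1$ and $\xi\in\T$,
$$
k_t(\xi)=\frac1{4\pi}\int_{|\zeta|<t}\frac{(1-|\zeta|^2)^2}{|1-\bar\zeta\xi|^2}\,m(\zeta)\,dA(\zeta).
$$
The function $k_t$ increases with $t$, and $\lambda$ is inner if and only if $k_1=\infty$ a.e. The following lemma uses only the bound on $m$ from Lemma \ref{ahlfors}.

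\begin{lemma}\label{w-lemma}
The integral (\ref{eq:w}) converges absolutely, $\Delta w=m$, and
$$
|w(z_1)-w(z_2)|\lesssim1+d(z_1,z_2),\qquad|w(t\xi)-k_t(\xi)|\lesssim1\quad(0\le t<1).
$$
In particular, $w(0)=O(1)$ and $w\ge-C$.
\end{lemma}

\begin{proof}
With $s=\bigl|\frac{z-\zeta}{1-\bar\zeta z}\bigr|$, the kernel in (\ref{eq:w}) equals
$$
\Bigl(\log s+\frac{1-s^2}2\Bigr)+\frac{|z|^2}2\cdot\frac{(1-|\zeta|^2)^2}{|1-\bar\zeta z|^2}.
$$
The first term is $O((1-s)^2)$ as $s\to1$. By M\"obius invariance, the integral of its absolute value against $(1-|\zeta|^2)^{-2}dA(\zeta)$ is a finite constant. The whole kernel is $O((1-|\zeta|)^2)$ as $|\zeta|\to1$, locally uniformly in $z$, and it differs from $\log|z-\zeta|$ by a harmonic function of $z$. Hence $\Delta w=m$ and $w=|z|^2L+O(1)$, where
$$
L(z)=\frac1{4\pi}\int_\D\frac{(1-|\zeta|^2)^2}{|1-\bar\zeta z|^2}\,m(\zeta)\,dA(\zeta)\lesssim\log\frac e{1-|z|}.
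$$
It follows that $w=L+O(1)$. The first estimate now follows from
$$
|\nabla L(z)|\lesssim\int_\D|1-\bar\zeta z|^{-3}\,dA(\zeta)\lesssim(1-|z|)^{-1}.
$$
For $|\zeta|<t$, the numbers $|1-\bar\zeta\xi|$ and $|1-t\bar\zeta\xi|$ are at least $1-t$ and differ by at most $1-t$. Therefore
\[
|L(t\xi)-k_t(\xi)|\lesssim\int_{|\zeta|>t}\frac{dA(\zeta)}{|1-t\bar\zeta\xi|^2}+(1-t)\int_{|\zeta|<t}\frac{dA(\zeta)}{|1-\bar\zeta\xi|^3}\lesssim1.\qedhere
\]
\end{proof}

Since $u-w$ is harmonic, there is a holomorphic function $g=g_\lambda$, unique up to a unimodular constant, such that
$$
|g|=\lambda e^{-w}.
$$
This will be our generator. We set
$$
d\nu=|g|^p\omega\,dA=e^{-pw}(1-|z|^2)\,m\,dA.
$$
For $b\in\D\setminus\{0\}$, let $Q(b)$ be the Carleson square consisting of the points $t\eta$ with $|b|\le t<1$, $\eta\in\T$ and $|\eta-b/|b||\le1-|b|$. We put $Q(0)=\D$.

\begin{lemma}\label{carleson}
For $0\le r<1$ and $b\in\D$,
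$$
\nu(\{|z|\ge r\})\lesssim\int_{\T}e^{-pk_r(\xi)}\,|d\xi|,\qquad\nu(Q(b))\lesssim(1-|b|)\,e^{-pw(b)}.
$$
In particular, $\|g\|\lesssim1$.
\end{lemma}

\begin{proof}
Let $J\subset\T$ be an arc or the whole circle, and let $J^*$ be the set of points of $\T$ within distance $1-r$ of $J$. For $r\le t<1$,
$$
\partial_tk_t(\xi)=\frac{t(1-t^2)^2}{4\pi}\int_{\T}\frac{m(t\eta)}{|1-t\bar\eta\xi|^2}\,|d\eta|\gtrsim t\int_{|\eta-\xi|<1-t}m(t\eta)\,|d\eta|.
$$
If $|\eta-\xi|<1-t$, then $w(t\eta)=k_t(\xi)+O(1)$ by Lemma \ref{w-lemma}. Fubini's theorem gives
$$
t(1-t^2)\int_Je^{-pw(t\eta)}m(t\eta)\,|d\eta|\lesssim\int_{J^*}e^{-pk_t(\xi)}\,\partial_tk_t(\xi)\,|d\xi|.
$$
The integrand on the right is the $t$-derivative of $-e^{-pk_t}/p$. Integrating over $r\le t<1$, we get
$$
\nu(\{t\eta:t\ge r,\ \eta\in J\})\lesssim\int_{J^*}e^{-pk_r(\xi)}\,|d\xi|.
$$
Taking $J=\T$ gives the first estimate. For the second, take $r=|b|$, let $J$ be the base of $Q(b)$, and note that $k_r=w(b)+O(1)$ on $J^*$.
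\end{proof}

Any $f\in X_\lambda$ can be written as $f=qg$ with $q$ holomorphic, and then $\Phi=(|f|/\lambda)^p=|q|^pe^{-pw}$. The function $|q|^p$ is subharmonic, and $w$ has bounded oscillation on hyperbolic balls of a fixed radius. Hence
\begin{equation}\label{eq:submean}
\sup_{D(z,R)}\Phi\lesssim\frac1{(1-|z|)^2}\int_{D(z,R+1)}\Phi\,dA.
\end{equation}
The average of $G(\cdot,\zeta)$ over $D(z,2)$ is $\lesssim(1-|z|^2)(1-|\zeta|^2)|1-\bar\zeta z|^{-2}$, as one sees by moving $z$ to the origin. Since $\Phi\le U_f$, it follows that
\begin{equation}\label{eq:V}
\Phi(z)\lesssim V(z):=\int_\D\frac{1-|z|^2}{|1-\bar\zeta z|^2}\,|f(\zeta)|^p\omega(\zeta)\,dA(\zeta).
\end{equation}

\begin{lemma}\label{nonzero}
If $\lambda$ is inner, then $g_\lambda\in X_\lambda$. If $\lambda$ is not inner, then $X_\lambda=\{0\}$.
\end{lemma}

\begin{proof}
If $\lambda$ is inner, then $\langle(|g|/\lambda)^p\rangle_r\asymp\int_{\T}e^{-pk_r}|d\xi|\to0$ by dominated convergence.

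For the second claim, let $f=qg\in X_\lambda$. We first check that $V$ has non-tangential limit $0$ almost everywhere. Fix $0<s<1$. The part of $V(z)$ coming from $\{|\zeta|<s\}$ tends to zero uniformly as $|z|\to1$. Since $|z-\zeta/|\zeta||\le2|1-\bar\zeta z|$, the remaining part is at most a constant times the Poisson integral of the radial projection of $\chi_{\{|\zeta|\ge s\}}|f|^p\omega\,dA$. By Fatou's theorem, the non-tangential upper limit of $V$ has $L^1(\T)$ norm $\lesssim\int_{|\zeta|\ge s}|f|^p\omega\,dA$. This tends to zero as $s\to1$.

If $k_1(\xi)<\infty$, then $w$ is bounded in every Stolz angle at $\xi$ by Lemma \ref{w-lemma}. Thus, if $\lambda$ is not inner, (\ref{eq:V}) shows that $q$ has non-tangential limit $0$ on a set of positive measure. By Privalov's uniqueness theorem, $q\equiv0$.
\end{proof}

\begin{lemma}\label{compactness}
Every sequence of metrics $\lambda_n$ has a subsequence which converges locally uniformly, either to zero or to a metric. If $\lambda_n$ converges pointwise to a metric $\lambda$, then, for a suitable choice of the unimodular constants, $g_{\lambda_n}\to g_\lambda$ locally uniformly. If $\lambda$ is inner, this convergence holds in $A^p_\omega$.
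\end{lemma}

\begin{proof}
Let $g_n,m_n,w_n$ be associated to $\lambda_n$. By Lemmas \ref{ahlfors} and \ref{carleson}, we may pass to a subsequence so that $g_n\to g$ locally uniformly and $(1-|z|^2)^2m_n\to(1-|z|^2)^2m$ weak-$*$ in $L^\infty$, for some functions $g$ and $m$. Define $w$ from $m$ by (\ref{eq:w}). Then $w_n\to w$ pointwise. The convergence is locally uniform, because $w_n$ and $\Delta w_n$ are locally uniformly bounded. Thus $\lambda_n=|g_n|e^{w_n}\to\lambda:=|g|e^w$ locally uniformly, and $\Delta w=m=\rho\lambda^p$. If $g\not\equiv0$, elliptic regularity shows that $\lambda$ is a metric, and $g=g_\lambda$.

For the second statement, normalize the $g_n$ to be non-negative at a point where $\lambda>0$, and apply the above to every subsequence. Finally, Lemma \ref{carleson} gives
$$
\limsup_{n\to\infty}\int_{|z|\ge r}|g_n|^p\omega\,dA\lesssim\int_{\T}e^{-pk_r(\xi)}\,|d\xi|,
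$$
where $k_r$ is associated to $\lambda$. If $\lambda$ is inner, the right hand side tends to zero as $r\to1$, and norm convergence follows.
\end{proof}

In particular, an increasing sequence of metrics converges to a metric. By (\ref{eq:inner}), the limit is inner if one of the terms is.

\section{A dilation argument}

The main step in the proof of Theorem \ref{main-thm} is the following.

\begin{theorem}\label{dilation}
Let $\lambda$ be an inner metric and $g=g_\lambda$. If $f=qg\in X_\lambda$, then
$$
q(rz)\,g(z)\to f(z)\qquad\text{in }A^p_\omega,\text{ as }r\to1.
$$
Consequently, $X_\lambda=[g_\lambda]$.
\end{theorem}

The last assertion follows from the first, since $q(rz)$ is bounded and $g\in X_\lambda$. We must show that $\int_\D|q(rz)-q(z)|^p\,d\nu(z)\to0$. We treat the regions $\{|z|<r\}$ and $\{|z|\ge r\}$ separately. As before, $\Phi=|q|^pe^{-pw}$.

\subsection{Estimate on the ball}

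Let $\Phi^*(z)=\sup_{D(z,2)}\Phi$. If $|z|<r$, then $d(z,rz)\le\log4<2$, and therefore
$$
|q(rz)-q(z)|^pe^{-pw(z)}\lesssim\Phi^*(z).
$$
By dominated convergence, the integral over $\{|z|<r\}$ tends to zero provided that
\begin{equation}\label{eq:maximal}
\int_\D\Phi^*\,(1-|z|^2)\,m\,dA<\infty.
\end{equation}
With $\Phi$ in place of $\Phi^*$, this integral equals $\|f\|^p$. However, $m$ may be very small where $\Phi$ is large, so (\ref{eq:submean}) is not enough, and we also use (\ref{eq:energy}).

Choose points $a_j$ so that the balls $D(a_j,1)$ cover $\D$ and the balls $D_j=D(a_j,4)$ have bounded overlap. Put $\Psi=\Phi^{1/2}$, let $c_j$ be the mean of $\Psi$ over $D_j$, and let $e_j=\int_{D_j}|\nabla\Psi|^2dA$. By the Poincar\'e inequality,
$$
\frac1{|D_j|}\int_{D_j}|\Psi-c_j|^2\,dA\lesssim e_j.
$$
Together with (\ref{eq:submean}), this gives $\Phi^*\lesssim c_j^2+e_j$ on $D(a_j,1)$. Since $m\lesssim1/|D_j|$ on $D_j$, we also have
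$$
c_j^2\int_{D_j}m\,dA\le2\int_{D_j}\Psi^2m\,dA+2\int_{D_j}|\Psi-c_j|^2m\,dA\lesssim\int_{D_j}\rho|f|^p\,dA+e_j.
$$
As $\int_{D_j}m\,dA\lesssim1$, we obtain
$$
\int_{D(a_j,1)}\Phi^*m\,dA\lesssim\int_{D_j}\bigl(\rho|f|^p+|\nabla\Psi|^2\bigr)\,dA.
$$
Multiply by $1-|a_j|^2$ and sum over $j$. The sum on the right is finite by (\ref{eq:energy}), which proves (\ref{eq:maximal}).

\subsection{Estimate on the annulus}

Let $r>1/2$. Cover $\{r\le|z|<1\}$ by squares $Q(b_j)$, where the $b_j$ are equally spaced on the circle $\{|z|=r\}$ and their number is comparable to $1/(1-r)$. There is an absolute constant $R$ such that $rz\in D(b_j,R)$ for all $z\in Q(b_j)$. By Lemmas \ref{w-lemma} and \ref{carleson} and by (\ref{eq:submean}),
$$
\int_{Q(b_j)}|q(rz)|^p\,d\nu(z)\lesssim(1-r)\sup_{D(b_j,R)}\Phi\lesssim\frac1{1-r}\int_{D(b_j,R+1)}\Phi\,dA.
$$
The balls $D(b_j,R+1)$ have bounded overlap, and on them $(1-r)/C\le1-|z|\le C(1-r)$. Summing over $j$, we get
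$$
\int_{|z|\ge r}|q(rz)|^p\,d\nu(z)\lesssim\sup_{1-t\le C(1-r)}\langle\Phi\rangle_t.
$$
The right hand side tends to zero as $r\to1$, by the definition of $X_\lambda$. We also have $\int_{|z|\ge r}|q|^p\,d\nu=\int_{|z|\ge r}|f|^p\omega\,dA\to0$. This completes the proof of Theorem \ref{dilation}. \qed

\section{Application to invariant subspaces}

By Theorem \ref{dilation}, $X_\lambda$ is cyclic, and so has index one, whenever $\lambda$ is inner. Combining that theorem with Lemma \ref{compactness} gives a fact which we use repeatedly:
\begin{itemize}
\item[$(*)$] If metrics $\lambda_n$ converge to an inner metric $\lambda$, and all the $g_{\lambda_n}$ lie in an invariant subspace $X$, then $X_\lambda\subset X$.
\end{itemize}

\subsection{Comparison of metrics}

\begin{lemma}\label{comparison}
Let $\lambda$ be an inner metric and $\sigma$ a submetric. Suppose that $\sigma/\lambda$ is locally bounded and
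$$
\liminf_{r\to1}\bigl\langle(\log^+(\sigma/\lambda))^2\bigr\rangle_r<\infty.
$$
Then $\sigma\le\lambda$.
\end{lemma}

\begin{proof}
The function $h=\log(\sigma/\lambda)$ extends continuously to $\D$ with values in $[-\infty,\infty)$. On $\{h>0\}$, it is $C^2$ and satisfies
$$
\Delta h\ge\rho\sigma^p-\rho\lambda^p=m(e^{ph}-1)\ge pmh.
$$
Choose $C$ so that $\tilde w=w+C\ge0$. For $\varepsilon>0$, let $h_\varepsilon=(h-\varepsilon-p\varepsilon\tilde w)^+$. Where $h_\varepsilon>0$, we have $h>\varepsilon$ and $\Delta h_\varepsilon\ge pm(h-\varepsilon)\ge0$. Hence $h_\varepsilon$ is subharmonic.

Take $r_n\to1$ such that the functions $h^+(r_n\xi)$ are bounded in $L^2(\T)$. Since $\lambda$ is inner, $\tilde w(r_n\xi)\to\infty$ a.e. Thus the functions $h_\varepsilon(r_n\xi)$ are uniformly integrable and tend to zero in measure. Their integrals tend to zero, so $h_\varepsilon\equiv0$. Letting $\varepsilon\to0$ gives $h\le0$.
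\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}(a)--(d)]
We start with (b). The upper bound follows from (\ref{eq:V}), since $V(a)\le4\|f\|^p/(1-|a|^2)$. For the lower bound, consider $f_a=g\cdot(1-\bar az)^{-N}\in X_\lambda$, where $N$ is a large integer. We may assume that $a\ne0$, since $\|g\|\lesssim1$ and $|g(0)|\asymp\lambda(0)$. For $\delta\ge1-|a|$, the set $\{z:|1-\bar az|\le\delta\}$ lies in $Q(b)$, where $b$ is the point of the segment $[0,a]$ with $1-|b|=\min(4\delta,1)$. We have $d(a,b)\lesssim1+\log\frac\delta{1-|a|}$. By Lemmas \ref{w-lemma} and \ref{carleson},
$$
\nu(\{|1-\bar az|\le\delta\})\lesssim\delta\Bigl(\frac\delta{1-|a|}\Bigr)^{C}e^{-pw(a)},
$$
with $C=C(p,K)$. Fix $N$ with $Np>C+1$. Summing over $\delta=2^j(1-|a|)$, we find that
$$
\|f_a\|^p\lesssim(1-|a|)^{1-Np}e^{-pw(a)}.
$$
Since $|f_a(a)|^p=\lambda(a)^pe^{-pw(a)}(1-|a|^2)^{-Np}$, this proves (b).

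(a) If $\lambda_1\le\lambda_2$, then $X_{\lambda_1}\subset X_{\lambda_2}$ by definition. Conversely, this inclusion and (b) give $\lambda_1\lesssim\lambda_2$, and Lemma \ref{comparison} improves this to $\lambda_1\le\lambda_2$. In particular, $\lambda\mapsto X_\lambda$ is injective on inner metrics.

(c) The condition is necessary because $(\log^+x)^2\lesssim x^p$. Suppose that it holds and $f\not\equiv0$. By (\ref{eq:sub}), $\sigma=|f|(\varepsilon+U_f)^{-1/p}$ is a submetric for every $\varepsilon>0$. As $\sigma\le\varepsilon^{-1/p}|f|$, Lemma \ref{comparison} gives $\sigma\le\lambda$. Letting $\varepsilon\to0$, we get $|f|^p\le\lambda^pU_f$, so $f\in X_\lambda$.

(d) Suppose that $\lambda_n\to\lambda$. By Lemma \ref{compactness}, every polynomial multiple of $g_\lambda$, and hence every element of $X_\lambda$, is a limit of elements of $X_{\lambda_n}$. If $f_{n_j}\in X_{\lambda_{n_j}}$ converge to $f$, then the inequality of Lemma \ref{potential} passes to the limit, and $f\in X_\lambda$.

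Conversely, suppose that $X_{\lambda_n}\to X_\lambda$, and let $\lambda'$ be a subsequential limit of the $\lambda_n$. Passing to the limit in the same inequality gives $|g_\lambda|^p\le(\lambda')^pU_{g_\lambda}$. Thus $\lambda'$ is a metric and $X_{\lambda'}\ne\{0\}$, so $\lambda'$ is inner by Lemma \ref{nonzero}. By the first part, $X_{\lambda'}=X_\lambda$, and therefore $\lambda'=\lambda$. Lemma \ref{compactness} now shows that the whole sequence converges to $\lambda$.
\end{proof}

\subsection{Cyclic subspaces}\label{sec:cyclic}

\begin{proof}[Proof of Theorem \ref{canonical-thm}]
By (\ref{eq:sub}), the function
$$
v_n=-\frac1p\log\bigl(e^{-pn}+U_H\bigr)\le n
$$
is a subsolution of $(\GCE_H)$, while the constant $n$ is a supersolution. The coefficient $\rho|H|^p$ is locally H\"older continuous. By the method of sub- and supersolutions, there is a solution on $\{|z|<r\}$ with boundary values $n$, which lies between $v_n$ and $n$. By the maximum principle, it decreases with $r$ and increases with $n$. Letting $r\to1$, we obtain solutions $u_{H,n}$ on $\D$ which increase with $n$ and satisfy $v_n\le u_{H,n}\le n$. They have boundary values $n$ in the sense that $\langle n-u_{H,n}\rangle_r\to0$.

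The metrics $\lambda_n=|H|e^{u_{H,n}}$ increase to a metric $\lambda_H$. By Lemma \ref{compactness} and Hurwitz's theorem, $\lambda_H$ has the same zeros as $H$, with multiplicity, so $u_{H,\infty}$ is a solution of $(\GCE_H)$. From $u_{H,n}\ge v_n$, we get $|H|^p\le\lambda_H^pU_H$. Thus $[H]\subset X_{\lambda_H}$, and $\lambda_H$ is inner by Lemma \ref{nonzero}. On the other hand, Lemma \ref{w-lemma} gives
$$
|g_{\lambda_n}|\lesssim\lambda_n\le e^n|H|,
$$
so $g_{\lambda_n}\in[H]$. By $(*)$, $X_{\lambda_H}\subset[H]$.

For the standard weights, a direct computation shows that the formula in the theorem defines a metric. It tends to infinity at the boundary, so its subspace contains the polynomials and equals $A^p_\alpha$. This metric is inner by Lemma \ref{nonzero}, and the last assertion follows from injectivity.
\end{proof}

\subsection{Subspaces of index one}

It remains to prove surjectivity. The idea is that if one divides out the superfluous zeros of a generic linear combination of two functions, then the resulting subspace contains both functions.

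\begin{lemma}\label{frostman}
Let $X$ be an invariant subspace of index one and $f_1,f_2\in X\setminus\{0\}$. There is an inner metric $\lambda$ such that $f_1,f_2\in X_\lambda\subset X$.
\end{lemma}

\begin{proof}
By Theorem \ref{canonical-thm}, we may assume that $f_1$ and $f_2$ are linearly independent. Let $Z_0$ be their set of common zeros. For $c\in\T$, put $F_c=f_1-cf_2$. For all but countably many $c$, the order of $F_c$ at each point of $Z_0$ is the minimum of the orders of $f_1$ and $f_2$. We consider only such $c$.

Let $P_n$ be the monic polynomial whose zeros are those of $F_c$ in $\{|z|<1-1/n\}\setminus Z_0$, counted with multiplicity. By Lemma \ref{division}, $F_c/P_n\in X$. The subspaces $[F_c/P_n]$ increase with $n$. By Theorem \ref{canonical-thm} and Theorem \ref{main-thm}(a), their metrics increase as well. The limit $\lambda_c$ is an inner metric, and $(*)$ gives
$$
F_c\in X_{\lambda_c}\subset X.
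$$
Each function $|F_c/P_n|/\lambda_c$ is locally bounded. Hence $\lambda_c$ vanishes only on $Z_0$, and there to order at most that of $f_1$. In other words, $|f_1|/\lambda_c$ is locally bounded.

Let $U=U_{f_1}+U_{f_2}$. By (\ref{eq:sub}), $\sigma=|f_1|U^{-1/p}$ is a submetric. Lemma \ref{potential} gives $|F_c|^p\le\lambda_c^pU_{F_c}\le2^p\lambda_c^pU$, and so
\begin{equation}\label{eq:frostman}
\sigma/\lambda_c\le2\,|f_1/F_c|.
\end{equation}
For every $\beta\in\mathbb C\setminus\{0\}$, we have $|1-c\beta|\ge\frac12\bigl|1-c\beta/|\beta|\bigr|$. Taking $\beta=f_2(z)/f_1(z)$, we see that, outside a discrete set of points $z$,
$$
\int_{\T}\bigl(\log^+|f_1(z)/F_c(z)|\bigr)^2\,|dc|\le C
$$
with an absolute constant $C$. Fix a sequence $r_n\to1$. By Fubini's theorem and Fatou's lemma,
$$
\liminf_{n\to\infty}\bigl\langle(\log^+|f_1/F_c|)^2\bigr\rangle_{r_n}<\infty
$$
for almost every $c$. For such $c$, (\ref{eq:frostman}) and Lemma \ref{comparison} give $\sigma\le\lambda_c$, that is, $(|f_1|/\lambda_c)^p\le U$. Since $\langle U\rangle_r\to0$, we have $f_1\in X_{\lambda_c}$. Then also $f_2=(f_1-F_c)/c\in X_{\lambda_c}$.
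\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main-thm}]
Let $X$ have index one, and let $(f_n)$ be a dense sequence in $X\setminus\{0\}$. Put $\lambda_1=\lambda_{f_1}$. Applying Lemma \ref{frostman} to $g_{\lambda_{n-1}}$ and $f_n$, we inductively find inner metrics $\lambda_n$ such that
$$
X_{\lambda_{n-1}}\cup\{f_n\}\subset X_{\lambda_n}\subset X.
$$
By (a), the $\lambda_n$ increase, so they converge to an inner metric $\lambda$. By $(*)$, $X_\lambda\subset X$. Since $X_\lambda$ is closed and contains every $f_n$, we conclude that $X=X_\lambda=[g_\lambda]$.
\end{proof}

\subsection{The space $A^2_1$}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\lambda=F^*\lambda_\D$. By the Littlewood--Paley identity, $F'\in A^2_1$. For $0<t<1$, the metric $\sigma=(tF)^*\lambda_\D$ is at most $C_t|F'|$, and so $(\sigma/\lambda_{F'})^2\le C_t^2\,U_{F'}$. Lemma \ref{comparison} gives $\sigma\le\lambda_{F'}$. Letting $t\to1$, we get
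\begin{equation}\label{eq:pullback}
\lambda\le\lambda_{F'}.
\end{equation}
Thus $|qF'|/\lambda_{F'}\le|q|(1-|F|^2)/2$, and (ii) follows from Theorem \ref{main-thm}(c) and Theorem \ref{canonical-thm}.

Suppose that $F$ is inner. Since $|F'|/\lambda=(1-|F|^2)/2$, we have $F'\in X_\lambda$, so $\lambda$ is inner by Lemma \ref{nonzero}. By (\ref{eq:pullback}), $X_\lambda\subset X_{\lambda_{F'}}=[F']$, and hence $X_\lambda=[F']$. The two formulas in (i) are now the definition of $X_\lambda$ and Theorem \ref{main-thm}(b).

Finally, suppose that $F$ is not inner. We use a standard sawtooth argument; for related results on hyperbolic area integrals, see \cite{GN}. There are a closed set $E\subset\T$ of positive measure and a constant $c<1$ such that $|F|\le c$ on
$$
\Omega=\{\zeta\in\D:\dist(\zeta,E)<2(1-|\zeta|)\}.
$$
The integral $\int_E|\xi-\zeta|^{-2}|d\xi|$ is $\lesssim1/(1-|\zeta|)$ and also $\lesssim1/\dist(\zeta,E)$. Using the first bound on $\Omega$, and the second bound with Lemma \ref{ahlfors} elsewhere, we get
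$$
\int_Ek_1(\xi)\,|d\xi|\lesssim\frac1{(1-c^2)^2}\int_\Omega|F'|^2(1-|\zeta|^2)\,dA+\int_{\D\setminus\Omega}\frac{dA(\zeta)}{\dist(\zeta,E)}.
$$
If $\zeta=t\eta\notin\Omega$ with $\eta\in\T$, then $1-t\le\dist(\eta,E)\le2\dist(\zeta,E)$. Hence each radius contributes at most $2$ to the last integral. Therefore $k_1<\infty$ a.e.\ on $E$, and $\lambda$ is not inner.
\end{proof}

\end{document}
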